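\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cD}{\mathcal D}\newcommand{\cC}{\mathcal C}
\newcommand{\st}{\mathsf t}\newcommand{\sh}{\mathsf h}\newcommand{\sa}{\mathsf a}
\newcommand{\bb}{\mathbf b}\newcommand{\bm}{\mathbf m}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

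\title{Power law growth of Sobolev norms for the cubic NLS\\ on almost every irrational torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the defocusing cubic Schr\"odinger equation on two-dimensional rectangular tori. For almost every choice of the periods and every $1<s<3/2$, we construct solutions which are arbitrarily small in $H^s$ at time zero, and whose $H^s$ norm exceeds a fixed positive power of $t$ along a sequence of times tending to infinity. Thus a generic torus has unbounded orbits, and the subpolynomial bound conjectured by Bourgain fails on it. We also obtain norm explosion from small data in polynomial time.

The resonances destroyed by irrationality are replaced by three-wave interactions assisted by a small one-dimensional solution. This solution is designed to switch each interaction on and off at prescribed times.
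\end{abstract}

\tableofcontents

\section{Introduction}

For the defocusing cubic Schr\"odinger equation on a compact surface, mass and energy control the $H^1$ norm. Growth of a higher Sobolev norm detects a transfer of energy to high frequencies. Bourgain \cite{Bou00} raised the following problem.

\begin{question}
Does the defocusing cubic NLS on the two-torus have solutions which are unbounded in $H^s$ for some $s>1$? How fast can their norms grow?
\end{question}

He conjectured that the growth is $O(t^\varepsilon)$ for every $\varepsilon>0$. The known upper bounds are polynomial \cite{Bou96,Sta,PTV}.

On the square torus, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} found solutions going from arbitrarily small to arbitrarily large $H^s$ norm. Guardia and Kaloshin \cite{GuK} estimated the time needed. Unbounded orbits were then obtained for modified nonlinearities \cite{Hani} and on $\R\times\T^2$ \cite{HPTV}. The first half of Question 1 has recently been answered.

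\begin{theorem}[Chen \cite{Chen}]
For every $s>1$, the defocusing cubic NLS on the square torus has solutions with arbitrarily small data in $H^s$ such that $\|u(t)\|_{H^s}\to\infty$. For $s>2$ there are solutions with $\log\|u(t)\|_{H^s}\asymp\sqrt{\log t/\log\log t}$.
\end{theorem}

All these constructions use resonant rectangles in $\Z^2$. On a generic rectangular torus only rectangles with sides parallel to the axes remain resonant. This obstructs the spreading of energy \cite{SW,HPSW}, and in dimension three it leads to better upper bounds \cite{Deng,DG}. Growth has therefore been expected to be weaker on irrational tori.

Giuliani and Guardia \cite{GG} showed that finite growth survives. On almost every torus they amplify the $H^s$ norm by any factor, in a time exponential in that factor. For a null set of well approximable tori they can start from small data. Giuliani \cite{Giu} later obtained polynomial times for data which are small in $L^2$. These works do not produce unbounded orbits.

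In this paper we prove that, on almost every rectangular torus, a single solution can grow like a power of time along a sequence of times.

\section{Main Results}

Let $\omega\ge1$ and $\T^2_{(1,\omega)}=\R/2\pi\Z\times\R/2\pi\omega^{-1}\Z$. We consider
\begin{equation}\label{eq:NLS}
iu_t=-\Delta u+|u|^2u,\qquad (x,y)\in\T^2_{(1,\omega)},
\end{equation}
and write $\|\cdot\|_s$ for the $H^s$ norm. The equation is globally well posed in $H^s$ for $s\ge1$ \cite{BGT}.

\begin{theorem}\label{thm:main}
There is a set $\mathcal S\subset[1,\infty)$ of full measure with the following property. For every $s\in(1,3/2)$ there is $\alpha=\alpha(s)>0$ such that, for all $\omega\in\mathcal S$ and $\mu>0$, equation \eqref{eq:NLS} has a solution with
\[
\|u(0)\|_s\le\mu,\qquad \limsup_{t\to+\infty}\,t^{-\alpha}\|u(t)\|_s=+\infty .
\]
\end{theorem}

\begin{theorem}\label{thm:time}
Let $\omega\in\mathcal S$ and $s\in(1,3/2)$. For all $K\gg1$ and $\mu\ll1$ there are a solution of \eqref{eq:NLS} and a time $0<T\le(K/\mu)^{C(s)}$ with $\|u(0)\|_s\le\mu$ and $\|u(T)\|_s\ge K$.
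\end{theorem}

We add a few remarks.
\begin{itemize}
\item Theorem \ref{thm:main} gives unbounded orbits on almost every rectangular torus, and disproves there the analogue of Bourgain's conjecture. With the polynomial upper bounds, it shows that the worst possible growth on these tori is of power type.
\item Theorem \ref{thm:time} replaces the null set and the exponential time of \cite{GG} by a full measure set and a polynomial time, in our range of $s$.
\item Functions of two variables solve the equation in any dimension. So both theorems hold on almost every rectangular torus of dimension $d\ge2$, the setting of \cite{DG} when $d=3$.
\item The exponent $\alpha$ is small and is not optimized. We do not treat $s\ge3/2$ or rational tori, and the growth occurs only along a sequence of times.
\item Several ideas come from earlier work. Generations of rectangles are from \cite{CKSTT}, and their anisotropic rescaling by a convergent of $\omega$ is from \cite{GG}. From \cite{Chen} we take the coupling of right triangles to a harmonic of a one-dimensional solution. We also follow \cite{Chen} in ending each stage at a one-dimensional solution and then restoring the earlier stages. The new ingredients are the synthesis of time dependent couplings, the round trip through logarithmically many generations, and the use of irrationality to separate the resonances.
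\end{itemize}

\subsection{Diophantine approximation}

Let $\mathcal S$ be the set of irrational $\omega\ge1$ such that all but finitely many convergents $p_0/q_0$ satisfy
\begin{equation}\label{eq:dio}
\dist(n\theta_0,\Z)\ge(n\log q_0)^{-2}\quad\text{for all }n\ge1,\qquad\text{where }\theta_0:=\omega^2q_0^2-p_0^2 .
\end{equation}

\begin{lemma}\label{lem:dio}
The set $\mathcal S$ has full measure. Let $\omega\in\mathcal S$ and fix $K\ge1$. For all large $H$ there are integers $p,q$ with $H^K\le p\le H^{K+3}$, $5\nmid p$, and
\[
\theta:=\omega^2q^2-p^2=N_0+\vartheta,\qquad N_0\in25\Z,\quad H^{3/2}\le|N_0|\lesssim H^2,\quad H^{-1/10}\le\vartheta\le50H^{-1/10}.
\]
\end{lemma}

\begin{proof}
Restrict $\omega$ to a bounded interval. On $|\omega-p_0/q_0|\le q_0^{-2}$ the quantity $\theta_0$ is bounded and $d\theta_0/d\omega\sim q_0^2$. So \eqref{eq:dio} fails there on a set of measure $O(q_0^{-2}\log^{-2}q_0)$. This is summable over the relevant $(p_0,q_0)$, and Borel--Cantelli applies.

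By \eqref{eq:dio} with $n=1$, the denominator following $q_0$ is $O(q_0\log^2q_0)$. Consecutive numerators are coprime. We can therefore pick a convergent with $5\nmid p_0$ and $H^K\le p_0\le H^{K+1}$.

Take $(p,q)=h(p_0,q_0)$ with $h=1+5j\in[H,2H]$. Then $\theta/25$ is a quadratic polynomial in $j$ with leading coefficient $\theta_0$. For $1\le l\le H^{1/8}$, Dirichlet's theorem gives a reduced fraction $a/d$ with $d\le H$ and $|l\theta_0-a/d|\le1/(dH)$. Condition \eqref{eq:dio} forces $d\ge H^{3/8-o(1)}$. By Weyl's inequality, the exponential sum of $l\theta/25$ over $j$ is $O(H^{13/16+o(1)})$. By the Erd\H os--Tur\'an inequality, the values $\theta/25$ have discrepancy $O(H^{-1/8})$ modulo one. So one of them has fractional part in $[H^{-1/10},2H^{-1/10}]$. The bounds on $N_0$ follow from $\log^{-2}q_0\le|\theta_0|\lesssim1$.
\end{proof}

\subsection{Heuristics}

Map $n=(a,b)\in\Z^2$ to the frequency $(pa,qb)$. Two perpendicular vectors $n_1,n_2$ and their sum then miss a three-wave resonance by $2\theta c$, where $c=b_1b_2$. We call $c$ the \emph{label} of the triangle. The cubic nonlinearity couples these three modes if the solution contains a harmonic with spatial frequency $0$ and temporal frequency $-2\theta c$. Since $\vartheta\ne0$, different labels require different frequencies modulo one.

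Such harmonics can be built into a small solution $V'(t,x)$ of the integrable one-dimensional equation. Many harmonics with nearby frequencies give an arbitrary slowly varying coupling for each label. The resonant system thus becomes a control system.

We use the controls to push a packet through $J$ generations, one at a time. This multiplies its $H^s$ norm by a power of $R=2^J$. We then reverse the controls to bring it back, and finally merge it into two modes of $V'$. All parameters are powers of $R$, so the time is a power of $R$. The solution converges exponentially to $V'$, and the process can start again from there.

\paragraph{Plan of the paper}
Section \ref{sec:birk} recalls the one-dimensional theory. Section \ref{sec:toy} constructs the frequency set and an orbit of the controlled model. Section \ref{sec:car} builds the one-dimensional solution that supplies the controls. Section \ref{sec:app} contains the approximation argument, and Section \ref{sec:end} the iteration.

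\section{Birkhoff coordinates}\label{sec:birk}

\subsection{Notations}

We rescale $y$ and multiply $u$ by $e^{2i\|u\|_0^2t}$. Equation \eqref{eq:NLS} becomes
\begin{equation}\label{eq:wick}
iu_t=\cL u+\cN(u),\qquad\cL=-\partial_x^2-\omega^2\partial_y^2,\qquad\cN(u)=(|u|^2-2\|u\|_0^2)u,
\end{equation}
on $(\R/2\pi\Z)^2$ with normalized measure. We identify functions with their Fourier coefficients and set $\langle f,g\rangle=\int f\bar g$. For $k=(j,l)$ and $k'=(j',l')$, put $Q(k,k')=jj'+\omega^2ll'$ and $Q(k)=Q(k,k)$. An integer $m$ also denotes the frequency $(m,0)$.

A function or frequency is \emph{axial} if it does not depend on $y$, and a frequency is \emph{transversal} otherwise. The corresponding projections are $\Pi_0$ and $\Pi_\perp$.

Fix $\omega\in\mathcal S$ and $s\in(1,3/2)$. We choose constants $1\ll C_1\ll C_2\ll C_3\ll C_4$ depending only on $s$. For a large integer $J$, set
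\[
R=2^J,\qquad\ell=R^{C_1},\qquad H=\ell^{C_2},\qquad\lambda=H^{-C_3}.
\]
Take $p,q$ from Lemma \ref{lem:dio} with $K=C_3C_4$, so that $p\ge\lambda^{-C_4}$. Choose an amplitude $A$ with
\[
\tfrac12\le A\,p^sR^{(s-1)/8}\le1,\qquad\varsigma:=2\pi\lambda A/R\in\Q .
\]
Exponents written $O(1)$ do not depend on the $C_i$. We write $\epsilon_p$ for any quantity that is $O(p^{-\sigma})$ with $\sigma=\sigma(s)>0$. In particular $\lambda^{-O(1)}\epsilon_p$ is again of this form. Multiplicative constants may depend on $\omega$, on $s$ and on the solution $V$ fixed in Section \ref{sec:car}, but not on $J$.

\subsection{The one-dimensional equation}

Let $h^\sigma$ be the space of Fourier coefficients of $H^\sigma(\T)$. We use the following results. Items (i) and (iii) are from \cite{GK}, item (ii) is \cite[Theorem 1.1 and Corollary 1.1]{KST}, and item (iv) is \cite[Theorem 18.1 and Corollary 18.2]{Mol}. See \cite[Section 2.1 and Appendix A]{Chen} for the present normalization, the covariance in (i), and a complement to the proof of (iv).

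\begin{theorem}\label{thm:birk}
There is a real analytic symplectic diffeomorphism $\Psi:\ell^2\to L^2(\T)$, with inverse $\Phi$, such that $\Psi(0)=0$, $d\Psi(0)=1$, and the following hold.
\begin{enumerate}
\item[(i)] $\Psi$ maps $h^1$ onto $H^1$, and $\Psi\big((e^{i(\phi+nx_0)}\xi_n)_n\big)=e^{i\phi}\Psi(\xi)(\cdot+x_0)$.
\item[(ii)] $\Psi-1:h^1\to H^2$ and $\Phi-1:H^1\to h^2$ are real analytic.
\item[(iii)] For axial $H^1$ solutions, \eqref{eq:wick} becomes $i\dot\xi_n=\Omega_n(I)\xi_n$, where $I_n=|\xi_n|^2$ and $\Omega_n=n^2+\chi_n(I)$.
\item[(iv)] $\chi$ is analytic from a neighborhood of $0$ in $\ell^2$ to $\ell^2$, with $\chi(0)=0$ and $d\chi(0)=-1$.
\end{enumerate}
\end{theorem}

Fix $\epsilon_0$ so small that the complex extensions of these maps are bounded on the balls of radius $10\epsilon_0$, and that $\chi+1$ is $\frac1{10}$-Lipschitz on the corresponding actions. All our axial functions have $\|\xi\|_{h^1}\le2\epsilon_0$.

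At such a point write $d\Psi=1+\cK$ and $d\Phi=1+\cK'$. By symplecticity, $\cK'$ is the real adjoint of $\cK$ up to conjugation by $i$. So (ii) and interpolation give
\begin{equation}\label{eq:smooth}
\cK,\ \cK':H^\sigma\to H^{\sigma+1},\qquad-2\le\sigma\le1 .
\end{equation}

\begin{definition}
An axial solution is \emph{admissible} if its Birkhoff coordinates have finite support $S_0\subset5\Z$, have norm less than $\epsilon_0$ in $h^1$, and satisfy $\Omega_n\in\sqrt2+\Q$ for $n\in S_0$.
\end{definition}

The zero solution is admissible. If $V$ is admissible, then $e^{i\sqrt2t}V$ is periodic in $t$ and $2\pi/5$-periodic in $x$.

Suppose that $V$ is an axial solution with Birkhoff support in $[-L,L]$. Complex translations of size $\sim L^{-1}$ in $x$ and $\sim L^{-2}$ in $t$ show that each derivative of $V$ is bounded by a power of $L$. The linearization of \eqref{eq:wick} at $V$ is
\begin{equation}\label{eq:lin}
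iz_t=\cL z+Wz+V^2\bar z-4\re\langle z,V\rangle V,\qquad W:=2|V|^2-2\|V\|_0^2 .
\end{equation}
Note that $W$ has zero mean.

\begin{lemma}\label{lem:wkb}
Let $V$ be as above, with $L\ge2$. Let $k=(j,l)$ with $|j|\ge L^C$, where $C$ is a large absolute constant, and put $\varphi=jx+ly-Q(k)t$.
\begin{enumerate}
\item[(a)] There are functions $a,\tilde a$ of $(t,x)$ with $a-1,\ \tilde a=O(L^{O(1)}|j|^{-1})$ such that, for $|\beta|\le1$, the function $z_k[\beta]=\beta ae^{i\varphi}+\bar\beta\tilde ae^{-i\varphi}$ solves \eqref{eq:lin} up to $O(L^{O(1)}j^{-2})$. The bounds hold in $C^4$ for the coefficients of $e^{\pm i\varphi}$.
\item[(b)] There is $c_V=O(L^{O(1)})$ such that $\chi_j=c_Vj^{-2}+O(L^{O(1)}|j|^{-3})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The last term of \eqref{eq:lin} is smaller than any power of $|j|^{-1}$. The remaining equations are
\[
ia_t+2ija_x+a_{xx}=Wa+V^2\bar{\tilde a},\qquad i\tilde a_t-2ij\tilde a_x+\tilde a_{xx}-2Q(k)\tilde a=W\tilde a+V^2\bar a .
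\]
The second is solved to any order by iteration, starting from $\tilde a=-V^2\bar a/2Q(k)$. For the first, take $a=1+a_1/j+a_2/j^2$, where $a_1,a_2$ have zero mean and
\[
2i\partial_xa_1=W,\qquad2i\partial_xa_2=Wa_1-i\partial_ta_1-\partial_x^2a_1 .
\]
Both right sides have zero mean, because $Wa_1=i\partial_x(a_1^2)$. This proves (a).

When $l=0$, the error is $j^{-2}f(t,x)+O(L^{O(1)}|j|^{-3})$, with $f$ quasi-periodic in $t$ and independent of $j$. A term $a_3/j^3$ removes the part of $f$ with zero mean. The mean is removed by letting $\beta$ solve $i\dot\beta=j^{-2}\mu(t)\beta$, for a quasi-periodic $\mu$ independent of $j$.

Call $z$ the resulting function and put $\eta=(d\Phi(V)z)_j$. Since $\xi_j=0$, we have $i\dot\eta=\Omega_j\eta+O(L^{O(1)}|j|^{-3}|\beta|)$. By \eqref{eq:smooth}, $\eta=\beta e^{-ij^2t}(1+O(L^{O(1)}/|j|))$. Comparing $t^{-1}\log\eta$ with $t^{-1}\log\beta$ as $t\to\infty$ gives (b), where $c_V$ is the time average of $\re\mu$.
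\end{proof}

\section{The set $\Lambda$ and the controlled model}\label{sec:toy}

\subsection{Construction of the set $\Lambda$}

Identify $n=(a,b)$ with $a+ib$, and let $\Gamma=(2+i)\Z[i]=\{a\equiv2b\bmod5\}$. A \emph{triangle} $(n_1,n_2;n_3)$ consists of two perpendicular \emph{parents} in $\Gamma$ and their \emph{child} $n_3=n_1+n_2$. We require that its \emph{label} $c=b_1b_2=-a_1a_2$ be nonzero. Set
\[
r=10,\qquad\sigma_1=8+4i,\quad\sigma_2=2-4i,\quad\sigma_3=1+3i,\quad\sigma_4=9-3i,
\]
\[
\Lambda_0=\{\pm\sigma_1,\dots,\pm\sigma_4\},\qquad\Lambda_j=\{i^k(1+i)^{j-1}(6+8i):0\le k\le3\},\quad1\le j\le J .
\]
Let $\Lambda=\{\pm r\}\cup\Lambda_0\cup\dots\cup\Lambda_J\subset\Gamma$. We single out the following \emph{families}:
\begin{itemize}
\item $\pm(\sigma_1,\sigma_2;r)$ and $\pm(\sigma_3,\sigma_4;r)$, with labels $-16$ and $-9$;
\item $\pm(\sigma_1,-\sigma_2;6+8i)$ and $\pm(\sigma_3,-\sigma_4;-8+6i)$, with labels $16$ and $9$;
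\item $(n,in;(1+i)n)$ for $n\in\Lambda_j$ and $1\le j<J$, with labels $\pm d_j$, where $d_1=48$, $d_2=28$ and $d_{j+2}=4d_j$.
\end{itemize}
Let $\cC$ be the set of these labels.

\begin{lemma}\label{lem:geom}
\begin{enumerate}
\item[(a)] If $(a,b)\in\Lambda\setminus\{\pm r\}$, then $5\nmid a$ and $5\nmid b$.
\item[(b)] If $n_1,n_2\in\Lambda$ are perpendicular, then $a_1+a_2\ne0$ and $b_1b_2\ne0$. If $n_1\ne n_3$ lie in $\Lambda$ and $n_2:=n_3-n_1\perp n_1$, then $a_2\ne0$ and $b_1b_2\ne0$.
\item[(c)] A triangle with label in $\cC$ and two vertices in $\Lambda$ is either a family, or has label $\pm d_j$ and parents in $\Lambda_{j-k}$ and $\Lambda_{j+k}$ for some $k\ge2$.
\item[(d)] The only labels in $\cC$ of the form $-b^2$ are $-16$ and $-9$. The only triangles with child $\pm r$ and label in $\cC$ are the four families with that child.
\item[(e)] At most four triangles have a given child $n$ and a given label $c$, and they exist only if $|n|^2\ge4|c|$.
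\end{enumerate}
\end{lemma}

\begin{proof}
In $\Gamma$, one coordinate is divisible by $5$ only if both are. The points in (a) are not divisible by $2-i$, so (a) follows.

Within $\Lambda_0$, and within the chain $\bigcup_{j\ge1}\Lambda_j$, all angles are multiples of $\pi/4$. The angle between a point of $\Lambda_0$ and a point of the chain has tangent of modulus $1/3$, $1/2$, $2$ or $3$.

Hence a perpendicular pair is either $\pm\sigma_1,\pm\sigma_2$, or $\pm\sigma_3,\pm\sigma_4$, or $n,\pm2^kin$ in the chain. In the last case $|b/a|\in\{4/3,3/4,7,1/7\}$, which is not a power of $2$. This gives the first part of (b). The second part is clear if $n_1\ne\pm r$. If $n_1=\pm r$, then $a_3=\pm10$, which contradicts (a).

For (c), suppose first that both parents are in $\Lambda$. The pair $n,\pm2^kin$ with $n\in\Lambda_i$ has label $\pm2^kd_i$. This lies in $\cC$ only if $k$ is even, and it then equals $\pm d_{i+k}$. The perpendicular pairs in $\Lambda_0$ are families.

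Now suppose that a parent $n_1=(a,b)$ and the child $(1+it)n_1$ are in $\Lambda$. The label is $tab$, and the child is longer than the parent. There are four cases.
\begin{itemize}
\item If both are in the chain, then $t=\pm1$ and we have a family.
\item If the child is $\pm r$, then $n_1\in\Lambda_0$ and we have a family.
\item If both are in $\Lambda_0$, the label has modulus $|ab|\in\{32,8,3,27\}$, which is not in $\cC$.
\item If $n_1\in\Lambda_0$ and the child is in the chain, then $|t|\in\{1/3,1/2,2,3\}$. Among the sixteen values of $|tab|$, only those with $|t|=|b/a|$ lie in $\cC$, and they give families.
\end{itemize}

For (d), note that $d_j$ is not a square, and that a triangle with child $\pm r$ has label $-b_1^2$. The equations $a_1+a_2=\pm10$ and $a_1a_2=b_1^2$, together with $n_1\in\Gamma$, leave only the families. Finally, (e) holds because the sum and product of $a_1,a_2$, and of $b_1,b_2$, are prescribed.
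\end{proof}

\subsection{The controlled model}

Given real functions $g_c(\st)$, consider the system for $(\beta_n)_{n\in\Gamma}$ in which each triangle with label $c$ contributes
\begin{equation}\label{eq:toy}
g_c\beta_{n_1}\beta_{n_2}\ \text{ to }\dot\beta_{n_3},\qquad-g_c\beta_{n_3}\bar\beta_{n_2}\ \text{ to }\dot\beta_{n_1},\qquad-g_c\beta_{n_3}\bar\beta_{n_1}\ \text{ to }\dot\beta_{n_2}.
\end{equation}
We set $g_c=0$ for $c\notin\cC$, and
\[
g_{-16}=g_{-9}=g,\qquad g_{16}=g_9=\gamma_0,\qquad g_{\pm d_j}=\gamma_j .
\]
We look for a real solution equal to $x_j$ on $\Lambda_j$, to $y$ on $\pm r$, and to zero elsewhere. Only one control is active at a time. The families then give
\begin{align*}
g:&\quad\dot x_0=-gx_0y,&&\dot y=2gx_0^2;\\
\gamma_0:&\quad\dot x_0=-\gamma_0x_0x_1,&&\dot x_1=\gamma_0x_0^2;\\
\gamma_j:&\quad\dot x_j=-2\gamma_jx_jx_{j+1},&&\dot x_{j+1}=\gamma_jx_j^2 .
\end{align*}

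Start from $x_0=X_0:=2^{-1/2}$, with all other amplitudes zero. A pulse $\gamma_0$ of area $\sa_0$ produces $X_1=X_0\tanh(X_0\sa_0)$ on $\Lambda_1$. For $j\ge1$, a pulse $\gamma_j$ of area $\sa_j$ then produces $X_{j+1}=2^{-1/2}X_j\tanh(\sqrt2X_j\sa_j)$ on $\Lambda_{j+1}$. Choose the areas so that every hyperbolic tangent equals $2^{-(s-1)/4}$. Then
\begin{equation}\label{eq:gain}
\sa_jX_j=O(1),\qquad X_j\gtrsim R^{-1},\qquad|n|^sX_J\gtrsim R^{(s-1)/4}\quad\text{for }n\in\Lambda_J .
\end{equation}

Let $\phi\ge0$ be a function of Gevrey class $2$, supported in $(0,1)$, with integral $1$. On $[0,R]$ define
\[
\gamma_j(\st)=\sa_j\big(\phi(\st-j-1)-\phi(\st-2J+j)\big),\qquad g(\st)=\int_0^\st\big(\phi(\st'-2J-1)-\phi(\st'-R+1)\big)d\st',
\]
and extend all controls with period $R$. Put $\sa(\st)=\int_0^\st g$.

The amplitudes are constant on $[0,1]$, and $x_J(J+1)=X_J$. On $[J+1,2J+1]$ the negative pulses undo the positive ones exactly. After that only $\Lambda_0$ and $\pm r$ are excited, with
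\begin{equation}\label{eq:sech}
x_0=2^{-1/2}\operatorname{sech}\sa,\qquad y=\tanh\sa .
\end{equation}
While $\gamma_j$ is active, the generations beyond $\Lambda_{j+1}$ vanish. So by Lemma \ref{lem:geom}(c), only families contribute, and $\beta$ solves \eqref{eq:toy} exactly on $[0,R]$.

We \emph{define} $\beta$ by \eqref{eq:sech} for all $\st\ge R$. There $x_0\le e^{-R/2}$, and the error in \eqref{eq:toy}, due to the returning pulses $\gamma_0$, is $O(R^{O(1)}x_0^2)$. At all times $\sum_n|\beta_n|\lesssim1$.

\section{Synthesis of the controls}\label{sec:car}

Fix an admissible solution $V$, with coordinates $\xi^0$, support $S_0$, and frequencies in $\sqrt2+D^{-1}\Z$. A \emph{harmonic} is a function $\psi e^{i(mx-\nu t)}$. The \emph{size} of a sum of harmonics is $\sum|\psi|$. A superscript $S$ denotes restriction to $S$.

\begin{proposition}\label{prop:car}
For large $J$ there are a set $S$ with $S_0\subset S\subset5\Z\cap[-H^3,H^3]$, an admissible solution $V'=\Psi(\xi^*(t))$ with support $S\cup\{\pm10p\}$ and frequencies $\Omega^*$, and numbers $\nu_c=-2\theta c+O(p^{-2})$, with the following properties.
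\begin{enumerate}
\item[(i)] The frequencies on $S_0$ are those of $V$, and $\|\xi^{*S}(t)-\xi^0(t)\|_{h^s}\le R^{-1}$. Moreover $\xi^*_{\pm10p}(0)=A_\pm>0$ with $|A_\pm-A|\le p^{-10}$.
\item[(ii)] Put $V^*=\Psi(\xi^{*S}(t))$. For each integer $c$ with $0<|c|\le R^2$,
\[
V^*=-\tfrac i2\lambda\,g_c(\lambda At)\,e^{-i\nu_ct}+V_c^{\rm nr}+V_c^\flat+V_c^{\rm err},
\]
where:
\begin{itemize}
\item $V_c^{\rm nr}$ has size $O(1)$, and its harmonics satisfy $\dist(\nu+2\vartheta c,\Z)\ge\lambda^6$;
\item $V_c^\flat$ has size at most $\lambda\ell^{-1/2}$, and its harmonics have $m\ne0$ or $|\nu-\nu_c|\ge1/2D$;
\item $V_c^{\rm err}$ has size at most $\lambda^{4.8}$.
\end{itemize}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the sites.} Write $-\frac i2g_c(\st)=\sum_fG_{c,f}e^{-2\pi if\st/R}$. We have $|G_{c,f}|\le R^2$. By Gevrey regularity, the terms with $|f|>R^3$ have total size smaller than any power of $R^{-1}$.

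We introduce \emph{blocks}, each with a pair $(c,f)$ attached. There are three blocks of the \emph{first kind} for each $c\in\cC$ and $|f|\le R^3$. There are three blocks of the \emph{second kind} for each nonzero $c\in\cC+\cC-\cC$ and $|f|\le3R^3$. In total there are at most $R^4$ blocks.

Let $\varrho\in(1.8,2)$ solve $1+\varrho^{-2}=(\varrho-1)^{-2}$. Give each block its own number $b\in100\Z\cap[\ell,1.01\ell]$, and five sites:
\[
m_1=5\lfloor\varrho b/5\rfloor,\quad m_2=-b,\quad m_3=m_1+m_2+5,\quad m_4=m_5+5,\quad10m_5=-2N_0c-25-\mathsf d,
\]
where $\mathsf d=m_1^2+m_2^2-m_3^2\sim\ell^2$. Since $\mathsf d\equiv25\bmod50$, all sites lie in $5\Z$. They are distinct, because $\mathsf d$ increases by $\gtrsim\ell$ between consecutive values of $b$, and $|N_0|\gg\ell^2$. Also $H\le|m_4|,|m_5|\le H^3$.

Let $S'$ be the set of these sites and $S=S_0\cup S'$. To block number $i$ associate the vector $\kappa^i=e_{m_1}+e_{m_2}-e_{m_3}+e_{m_4}-e_{m_5}\in\Z^{S'}$. Write $[\kappa]=\sum_m\kappa_m$ and $\kappa\cdot\bm=\sum_m\kappa_mm$. Then
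\[
[\kappa^i]=1,\qquad\kappa^i\cdot\bm=0,\qquad\sum_m\kappa^i_mm^2=-2N_0c .
\]
By Lemma \ref{lem:wkb}(b) and the choice of $\varrho$,
\begin{equation}\label{eq:shift}
\kappa^i\cdot\chi(I^0)=O(\ell^{-3}).
\end{equation}

\emph{Step 2: the harmonic created by a block.} Suppose that the actions on $S_0$ are close to $I^0$, and that in each block
\begin{equation}\label{eq:range}
\tfrac12\ell^{-3}\le I_{m_1},I_{m_2},I_{m_3}\le R^{O(1)}\ell^{-3},\qquad\lambda^3\le I_{m_4},I_{m_5}\le H^{O(1)}\lambda .
\end{equation}
Write $\xi_m=\sqrt{I_m}e^{i\phi_m}$. By Theorem \ref{thm:birk}(i),
\[
\Psi(\xi^S)=\sum_{[\kappa]=1}\psi_\kappa\,e^{i\kappa\cdot\phi+i(\kappa\cdot\bm)x},\qquad\kappa=(\kappa^0,\kappa')\in\Z^{S_0}\times\Z^{S'} .
\]
Move the phases into the complex domain, staying within the $\ell^2$ ball and the $h^1$ ball respectively. This gives $\sigma_0>0$ such that
\begin{align}
|\psi_\kappa|&\lesssim e^{-\sigma_0|\kappa^0|}\prod_{m\in S'}(R^6\sqrt{I_m})^{|\kappa_m|},\label{eq:c1}\\
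|\psi_\kappa-\psi_\kappa^{\rm lin}|&\lesssim(1+|\kappa\cdot\bm|)^{-2}e^{-\sigma_0|\kappa^0|}\prod_{m\in S'}(R^6|m|\sqrt{I_m})^{|\kappa_m|}.\label{eq:c2}
\end{align}
Here $\psi^{\rm lin}_{e_m}=\sqrt{I_m}$, and $\psi_\kappa^{\rm lin}=0$ otherwise. In particular, indices with $|\kappa|>R$ contribute less than any power of $R^{-1}$, and we ignore them below. The equation gives
\begin{equation}\label{eq:hom}
\Big(\sum_m\kappa_mm^2-(\kappa\cdot\bm)^2+O(|\kappa|)\Big)\psi_\kappa=\sum_{\kappa_1-\kappa_2+\kappa_3=\kappa}\psi_{\kappa_1}\bar\psi_{\kappa_2}\psi_{\kappa_3}.
\end{equation}
We claim that, for every block,
\begin{equation}\label{eq:block}
\sum_{\kappa^0}\big|\psi_{(\kappa^0,\kappa^i)}-P_i\mathbf 1_{\kappa^0=0}\big|\le R^{O(1)}\ell^{-1}|P_i|,\qquad P_i:=-\frac{2\sqrt{I_{m_1}\cdots I_{m_5}}}{\mathsf d\,N_0c}.
\end{equation}

Consider first $\kappa''=e_{m_1}+e_{m_2}-e_{m_3}$. All sums in this paragraph are over $\kappa^0$, and bounds are relative to the product of the amplitudes $\sqrt{I_m}$ involved. If $\pm\kappa'$ consists of two or three of the terms of $\kappa''$, the factor on the left of \eqref{eq:hom} has modulus $\gtrsim\ell^2$. So these coefficients sum to $R^{O(1)}\ell^{-2}$. If $\pm\kappa'$ consists of one term, \eqref{eq:c2} shows that the coefficients equal $\psi^{\rm lin}$ up to $R^{O(1)}\ell^{-1}$. Now apply \eqref{eq:hom} with $\kappa'=\kappa''$. Products in which some site occurs in excess gain $R^{O(1)}\ell^{-3}$, by \eqref{eq:c1}. Only the two products of three linear terms remain, and the factor on the left is $\mathsf d+O(R^2)$. Thus
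\[
\psi_{(\kappa^0,\kappa'')}=2\mathsf d^{-1}\sqrt{I_{m_1}I_{m_2}I_{m_3}}\,\mathbf 1_{\kappa^0=0},
\]
up to a total relative error $R^{O(1)}\ell^{-1}$.

Next apply \eqref{eq:hom} with $\kappa'=\kappa^i$. The factor on the left is $-2N_0c+O(R^2)$. We measure the right side in units of $\sqrt{I_{m_4}I_{m_5}}$.
\begin{itemize}
\item Products containing further sites of type $m_4$ or $m_5$ contribute $H^{O(1)}\lambda$.
\item If $m_4$ and $m_5$ occur in the same factor, the left factor in \eqref{eq:hom} for that index has modulus at least $H$. These products contribute $R^{O(1)}H^{-1}$.
\item If they occur in different factors, \eqref{eq:c2} replaces both factors by their linear parts, with error $R^{O(1)}H^{-1}$. What remains is $2\psi_{(\kappa^0,\kappa'')}$.
\end{itemize}
Since $H\ge\ell^{10}$, this proves \eqref{eq:block}.

\emph{Step 3: the actions.} Choose $\tilde\theta\in\Q$ and $\nu_*\in\sqrt2+\Q$ with $|\tilde\theta-\theta|,|\nu_*|\le p^{-3}$, and set $\nu_c=\nu_*-2\tilde\theta c$. We impose
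\begin{equation}\label{eq:tune}
\Omega_n(I)=\Omega_n(I^0)\quad(n\in S_0),\qquad\kappa^i\cdot\Omega(I)=\nu_c+f\varsigma\quad\text{for each block}.
\end{equation}
The second condition prescribes for $\kappa^i\cdot\chi$ a value which is $O(R^2\vartheta)=O(\ell^{-3})$. Put
\[
I_{m_1}=\ell^{-3}+\max(z_i,0),\qquad I_{m_2}=\ell^{-3},\qquad I_{m_3}=\ell^{-3}+\max(-z_i,0).
\]
Since $\chi+1$ is $\frac1{10}$-Lipschitz, \eqref{eq:tune} is a contraction in $\ell^2$ for the unknowns $(z_i)$ and $(I_n-I^0_n)_{n\in S_0}$. First take all other actions equal to zero. By \eqref{eq:shift}, the solution has norm $R^{O(1)}\ell^{-3}$.

Now set $I_{\pm10p}=A^2$. In each block choose $I_{m_4}=I_{m_5}$ so that $|P_i|=\lambda R^3$ for the first kind and $|P_i|=\lambda^{2.9}$ for the second kind. Solve \eqref{eq:tune} again. The unknowns move by $H^{O(1)}\lambda$, so each $P_i$ changes by a factor $1+o(1)$, and \eqref{eq:range} holds.

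Let $\mathcal M$ be the group generated by the $\kappa^i$. Let $d_0$ be the least integer with $\ell^{-d_0}\le\lambda^6$; it does not depend on $J$. By Theorem \ref{thm:birk}(iv), we may move the frequencies at $m_1,\dots,m_4$ in every block independently, within intervals of length $\lambda^4$, while keeping \eqref{eq:tune}. This changes the actions by at most $R^3\lambda^4$.

If $\kappa'\notin\mathcal M$, then $\kappa'\cdot\Omega$ is a nonconstant affine function of these parameters, with integer slopes. There are at most $\lambda^{-1}$ vectors with $|\kappa'|\le d_0$. So for most values of the parameters,
\begin{equation}\label{eq:sep}
\dist\big(\kappa'\cdot\Omega+(1-[\kappa'])\sqrt2+2\vartheta c,\ D^{-1}\Z\big)>\lambda^6\qquad(\kappa'\notin\mathcal M,\ |\kappa'|\le d_0,\ |c|\le R^2).
\end{equation}
Choose such parameters in $\sqrt2+\Q$. By \eqref{eq:tune}, the frequencies at the sites $m_5$ then lie in $\sqrt2+\Q$ too. Finally, move the frequencies at $\pm10p$ into $\sqrt2+\Q$ by an arbitrarily small change of the actions, keeping those on $S$ fixed.

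We keep the phases of $\xi^0$ on $S_0$. Since $\|\xi^{*S}-\xi^0\|_{h^s}\le R^{O(1)}\ell^{s-3/2}$ and $s<3/2$, item (i) holds and $V'$ is admissible.

\emph{Step 4: the phases.} The harmonic of index $\kappa$ in $V^*$ has frequency $\kappa\cdot\Omega^*$, and $\kappa^0\cdot\Omega^*\in(1-[\kappa'])\sqrt2+D^{-1}\Z$. Fix $c$. We sort the indices as follows.

Those with $|\kappa'|>d_0$ have total size $O(\lambda^6)$ by \eqref{eq:c1}, and go into $V_c^{\rm err}$. Those with $\kappa'\notin\mathcal M$ go into $V_c^{\rm nr}$, by \eqref{eq:sep}.

Now let $\kappa'=\sum n_i\kappa^i$, and put $c'=\sum n_ic_i$ and $f'=\sum n_if_i$. If $\sum n_i\ne1$, the harmonic goes into $V_c^{\rm nr}$ because $\sqrt2$ is irrational. If $\sum n_i=1$, its frequency lies in $\nu_{c'}+f'\varsigma+D^{-1}\Z$. When $c'\ne c$ it goes into $V_c^{\rm nr}$, because $H^{-1/10}\le\vartheta\le50H^{-1/10}$.

It remains to treat $\sum n_i=1$ and $c'=c$. Call such an index \emph{principal} if $\kappa^0\cdot\bm=0$ and $\kappa^0\cdot\Omega^*=0$. The other indices form $V_c^\flat$. By \eqref{eq:block} and \eqref{eq:c1}, its size is at most $R^{O(1)}\lambda\ell^{-1}$.

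A principal harmonic is a multiple of $e^{-i(\nu_c+f'\varsigma)t}$. By \eqref{eq:block}, the principal indices with $\kappa'=\kappa^i$ contribute a coefficient $(1+o(1))P_ie^{i\kappa^i\cdot\phi}$, whose phase is at our disposal. Three complex numbers with moduli $(1+o(1))P$ and free phases can add up to any number of modulus at most $P$.

Choose the phases in the three blocks of the first kind attached to $(c,f)$ so that their sum is $\lambda G_{c,f}$. The principal indices with $\sum|n_i|=3$ that involve only blocks of the first kind have total size $H^{O(1)}\lambda^3$. Their pairs $(c,f)$ are among those of the second kind, and we cancel them exactly by choosing the phases of those blocks. By \eqref{eq:c1}, all other principal indices have total size $H^{O(1)}\lambda^{4.9}$. They go into $V_c^{\rm err}$, together with the Fourier tail of $g_c$.
\end{proof}

\section{Approximation argument}\label{sec:app}

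\subsection{Setting}

We consider solutions with Fourier support in the group
\[
\mathbb L=\{(j,q\eta):\ j\equiv2p\eta\bmod5\}.
\]
It contains the axial frequencies $5\Z$ and the points $\hat n=(pa,qb)$ for $n\in\Gamma$. Note that
\[
Q(\hat n_1,\hat n_2)=p^2\,n_1\cdot n_2+\theta b_1b_2 .
\]
Write $u=U+w$ with $U=\Pi_0u$, and put $\xi=\Phi(U)$. The slow time is $\st=\lambda At$.

Define reference frequencies by $\tilde Q_{\pm r}=\Omega^*_{\pm10p}$ and $\tilde Q_n=Q(\hat n)$ for $n=\pm\sigma_2,\pm\sigma_4$. The others are determined recursively by requiring $\tilde Q_{n_1}+\tilde Q_{n_2}-\tilde Q_{n_3}=\nu_c$ on every family. By Lemma \ref{lem:wkb}(b) and Theorem \ref{thm:birk}(iv),
\[
\tilde Q_n=Q(\hat n)+O(H^{O(1)}p^{-2}).
\]
The reference packet is
\[
\bb(t)=\sum_{n\in\Lambda}A\beta_n(\st)\,e^{i(\hat n\cdot(x,y)-\tilde Q_nt)}=\bb_0+\bb_\perp ,
\]
where we add the constant $A_\pm-A$ to the coefficients $A\beta_{\pm r}$. The error is
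\[
E=(\zeta,\ w-\bb_\perp),\qquad\zeta=\xi-\xi^S-\bb_0 .
\]
We measure it in the norm
\[
\|f\|_*^2=\sum_k\max(1,Q(k)/N^2)^2|f_k|^2,\qquad N=p\lambda^{-2}.
\]
Define a weight by $\rho=A\operatorname{sech}\sa(\st)$ for $\st\le R$, and $\rho=\rho|_{\st=R}\,e^{-(\sa(\st)-\sa(R))/2}$ for $\st\ge R$. Put $\delta=\lambda^{7/2}\rho$. The coefficients of $\bb$ and $\bb_\perp$ have $\ell^1$ norms $O(A)$ and $O(\rho)$. Also $\int_\st^\infty\rho\,d\st'\lesssim J\rho(\st)$.

We say that $u$ is \emph{trapped} at time $t$ if, with $\ell^2$ norms on $S$,
\begin{equation}\label{eq:trap}
\|E\|_*\le\delta,\qquad|I^S-I^{*S}|\le\lambda^{5.8}\rho,\qquad|\xi^S-\xi^{*S}(t)|\le\lambda^{4.7}\rho/A .
\end{equation}

For $n\in\Lambda_0$, let $E_n$ be $e^{i\tilde Q_nt}$ times the coefficient of $w-\bb_\perp$ at $\hat n$. Each of the four families with child $\pm r$ defines a number $(E_{n_1}+\bar E_{n_2})/\sqrt2$. These numbers form a vector $E^s\in\C^4$. Let $E^c$ be the real orthogonal complement, so that $\|E\|_*^2=|E^s|^2+\|E^c\|_*^2$.

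Finally, fix $\tau\sim p^{1/2}$ such that $\sh:=\lambda A\tau$ is the inverse of an integer. Since $1<s<3/2$, each of
\begin{equation}\label{eq:scales}
NA,\qquad\tau^2A,\qquad(p\tau A)^{-1},\qquad(p^2A)^{-1}
\end{equation}
is $\epsilon_p$.

\subsection{One time step}

\begin{proposition}\label{prop:step}
Let $u$ be trapped at a time $t\in\tau\Z$ with $t\ge\tau$. Then $\|E\|_*\le2\delta$ on $[t-\tau,t]$. The following estimates hold, with right sides evaluated at time $t$.
\begin{enumerate}
\item[(a)] If $\st\le R$, then
\[
\|E(t-\tau)\|_*^2\le\big(1+2\sh(gy+\mathfrak h)\big)\|E\|_*^2+\sh\ell^{-1/4}\delta^2,
\]
where $\mathfrak h=Cgx_0+C\sum_j|\gamma_j|X_j$. In particular $\int_0^R\mathfrak h\le C(s)J$.
\item[(b)] If $\st>R$, then
\[
|E^s(t-\tau)-(1+\sh g)E^s|\lesssim\sh\ell^{-1/4}\delta,\qquad\|E^c(t-\tau)\|_*^2\le\|E^c\|_*^2+C\sh\ell^{-1/4}\delta^2 .
\]
\item[(c)] Over the step, $I^S$ changes by at most $\tau\lambda^{6.9}\rho^2$, and $e^{i\Omega^*t}\xi^S$ changes by $O(\tau\lambda^{5.8}\rho)$.
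\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: products.} Cauchy--Schwarz gives $\|ff'\|_*\lesssim N\|f\|_*\|f'\|_*$. The factor $N$ improves to $N^{1/2}$ if $f$ is axial.

Call $f$ a \emph{wave of size} $M$ if $\|f\|_*\le M$ and $\int\|(i\partial_t-\cL)f\|_*\le M$ on each unit time interval. We use the estimate of Bourgain and Demeter \cite{BD}:
\[
\|e^{-it\cL}f\|_{L^4([0,1]\times\T^2)}\le C_\varepsilon K^\varepsilon\|f\|_0\qquad\text{if $f$ has Fourier support in a ball of radius $K$}.
\]
Decompose dyadically above $N$, and cut the higher frequency factor into cubes of the size of the lower one. With Duhamel's formula, and $\varepsilon$ small, we get for waves of sizes $M,M'$ and on unit intervals
\begin{equation}\label{eq:bil}
\int\big(\|ff'\|_*+\|f\bar f'\|_*\big)\le\lambda^{-1/50}MM' .
\end{equation}

Since $\|f\|_1\lesssim N\|f\|_*$, Theorem \ref{thm:birk} shows that the first two derivatives of $\Psi$ and $\Phi$ are bounded in the norm $\|\cdot\|_*$. By \eqref{eq:smooth}, multiplication by $\cK\zeta$ has norm $O(\|\zeta\|_*)$. If $\mathsf P$ is the projection on $|m|\le p^{1/8}$, then \eqref{eq:smooth} also gives
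\begin{equation}\label{eq:low}
\|\cK-\mathsf P\cK\mathsf P\|_*+\|\cK'-\mathsf P\cK'\mathsf P\|_*\lesssim p^{-1/8}.
\end{equation}

\emph{Step 2: the equations.} In this proof $V$ denotes the axial solution with coordinates $\xi^S(t)$ at time $t$. The objects $W$, $\cK$, $\cK'$ are taken at $V$.

Let $\mathbf v$ be $\bb_\perp$ with each exponential replaced by the approximate solution of Lemma \ref{lem:wkb}(a), and put $e=w-\mathbf v$. Then $\mathbf v-\bb_\perp=O(H^{O(1)}\rho/p)=\epsilon_p\tau A\rho$. So we may replace $E$ by $(\zeta,e)$ in (a) and (b).

We argue by continuity, assuming that $e$ and $\zeta$ are waves of size $O(\delta)$. Step 3 improves this assumption. The forcing of $\xi$ is then $O(\lambda^{-1}\rho^2)$ on unit intervals. So the actual coordinates $\xi^S$ differ from those of $V$ by $O(\lambda^{-1}\tau^2A^2)$ during the step. By Taylor's formula and \eqref{eq:smooth},
\[
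U=V+\bb_0+(1+\cK)\zeta+z',
\]
where multiplication by $z'$ has norm $\epsilon_pA$.

The quadratic part of $\cN$ at $V$ is
\[
\cQ(Z)=\bar VZ^2+2V|Z|^2-2\|Z\|_0^2V-4\re\langle Z,V\rangle Z .
\]
We also write $\cQ$ for its polarization. Let $\bb'$ be obtained from $\bb$ by replacing $A\beta_n$ with $i\lambda A^2\dot\beta_n$. Step 1 and \eqref{eq:scales} give
\begin{align}
(i\partial_t-\cL)e&=We+V^2\bar e+\Pi_\perp\big[\cQ(\bb)+2\cQ(\bb,e+(1+\cK)\zeta)-\bb'\big]+O(\lambda^5A\rho),\label{eq:e}\\
\dot\xi+i\Omega(I)\xi&=-(1+\cK')\,i\,\Pi_0\big[\cQ(\bb_\perp)+2\cQ(\bb_\perp,e)\big]+O(\lambda^{-1/20}\delta^2).\label{eq:xi}
\end{align}
The remainders are measured in $L^1$ on unit intervals, with values in $\|\cdot\|_*$. Indeed, the cubic terms gain $NA$, the terms quadratic in the error are bounded by \eqref{eq:bil}, and the residual of $\mathbf v$ is $O(H^{O(1)}p^{-2}\rho)$.

By \eqref{eq:trap}, $|\Omega(I)-\Omega^*|\lesssim\lambda^{5.8}\rho$. So \eqref{eq:xi}, restricted to the complement of $S$, is also the equation for $\zeta$, after subtracting $\Pi_0\bb'$ and up to $O(\lambda^5A\rho)$. Remainders of this size are acceptable in (a) and (b), because
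\begin{equation}\label{eq:accept}
\lambda^{4.6}A\rho\ll\lambda A\ell^{-1/4}\delta .
\end{equation}

\emph{Step 3: the linear terms.} We repeatedly integrate by parts in time. In a sum of products of Fourier coefficients of waves, this gains the inverse of the frequency of the free oscillation. The cost is $H^{O(1)}$, from the derivatives of $V$.

In $\im\langle V^2\bar e,e\rangle_*$ that frequency is $Q(k)+Q(k')\gtrsim p^2$. In $\im\langle We,e\rangle_*$ only the difference of the squared weights at $k$ and $k-m$ survives, because $W$ is real. Relative to the weights, this difference is $O((1+|m|)^{O(1)}N^{-2}|Q(k)-Q(k-m)|)$. Hence, on any part of the step,
\[
\Big|\int\im\langle We+V^2\bar e,e\rangle_*\Big|\le H^{O(1)}\tau p^{-2}\delta^2=\epsilon_p\tau A\delta^2 .
\]
All other forcing terms integrate to $O(\lambda^{-1}\tau A\rho)=\epsilon_p\delta$. This closes the continuity argument.

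Call $k=(j,l)$ \emph{high} if $|j|\ge p/R$. For such $k$ and $0<|m|\le p^{1/8}$, we have $|Q(k)-Q(k-m)|\gtrsim p/R$. Since $W$ has zero mean, one more integration by parts gives:
\begin{equation}\label{eq:frozen}
\text{the high parts of }e^{it\cL}e\text{ and }e^{it\cL}\zeta\text{ vary by }\epsilon_p\delta\text{ during the step.}
\end{equation}
For $\zeta$ this follows instead from Lemma \ref{lem:wkb}(b).

\emph{Step 4: large divisors.} To prove (a), pair \eqref{eq:e} with $e$ and \eqref{eq:xi} with $\zeta$. To prove (c), pair \eqref{eq:xi} with $\xi^S$ or with a uniformly rotating vector on $S$. The quadratic terms become sums of monomials
\[
\bar V_m\,f_{k_1}f'_{k_2}\overline{f''_{k_3}},\qquad k_1+k_2=k_3+m,
\]
and their conjugates. We call $k_1,k_2$ the parents and $k_3$ the child. At least one of the three legs is a mode of $\bb$, and at least two are transversal. The last two terms of $\cQ$ cancel exactly the monomials with $k_1=m$ or $k_2=m$. We may assume $|m|\le p^{1/8}$.

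The three legs oscillate freely with frequency $m^2-2\cD$, where
\[
\cD=Q(k_1-m,k_2-m).
\]
By \eqref{eq:low} we may replace $\cK,\cK'$ by their low frequency parts. The legs that they produce are not high, and they are waves at the cost of a factor $H^{O(1)}p^{1/4}$. So all monomials with $|\cD|\ge p^{1/2}$ gain a factor $\epsilon_p$ by integration by parts.

We now classify the others. Write $k_i=(j_i,q\eta_i)$, and let $\hat n=(pa,qb)$ be the leg taken from $\bb$. Cases (I)--(IV) have exactly one such leg.

\begin{enumerate}
\item[(I)] \emph{$\hat n$ is a parent and the other two legs are transversal.} Together these monomials are multiplication of $e$ by the real function $4\re(\bar V\bb)-4\re\langle\bb,V\rangle$. We do not split them according to $\cD$. In the energy identity only the commutator with the weight remains. It is $O(A\,pR/N)=O(\lambda^2RA)$, which is acceptable.

\item[(II)] \emph{$\hat n$ is transversal and the parent $k_1$ is axial.} Then $\cD=(j_1-m)(j_2-m)$, with $j_1\ne m$. By Lemma \ref{lem:geom}(a), $j_2\equiv2pb\not\equiv0\bmod5$, so $j_2\ne m$ as well. Either $j_2=pa$ or $j_1+j_2=pa+m$. In both cases $|\cD|\ge p/2$, so this case does not occur.

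\item[(III)] \emph{$\hat n=k_1$ is transversal and the child is axial.} Then $(pa-m)(j_2-m)=p^2b^2+O(p^{1/2})$. So $j_2$ has the sign of $a$, and both $k_2$ and $k_3$ are high. We put $c=\eta_1\eta_2=-b^2$.

\item[(IV)] \emph{$\hat n$ is the child and both parents are transversal.} Then $Q(k_1-m)+Q(k_2-m)=Q(\hat n-m)+O(p^{1/2})$. So $|j_i|\lesssim pR^{1/2}$ and $|\eta_i|\lesssim R^{1/2}$. Since $|(j_1-m)(j_2-m)|\gtrsim p^2$, both parents are high. We put $c=\eta_1\eta_2$.

\item[(V)] \emph{Two legs are modes of $\bb$.} If they are the parents, then $\cD=p^2n_1\cdot n_2-mp(a_1+a_2)+O(p^{1/4})$. If they are $\hat n_1$ and the child $\hat n_3$, put $n_2=n_3-n_1\ne0$. Then $\cD=p^2n_1\cdot n_2-mpa_2+O(p^{1/4})$. By Lemma \ref{lem:geom}(b), $|\cD|<p^{1/2}$ forces $m=0$, and the legs come from a triangle of $\Gamma$. Its label is $c=\eta_1\eta_2$, and the third leg is high.
\end{enumerate}

A leg which is axial and not high never occurs in (III)--(V). So for (c) all quadratic terms in \eqref{eq:xi} gain $\epsilon_p$. Only the remainder $O(\lambda^{-1/20}\delta^2)$ is left, and (c) follows.

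\emph{Step 5: small divisors.} In cases (III)--(V) we have $0<|c|\le R^2$, and all legs have weight one. By \eqref{eq:frozen} we may freeze their amplitudes. We also freeze $\beta$ and the controls.

By \eqref{eq:trap} we may replace $V$ by $V^*$, at relative cost $H^{O(1)}\lambda^{4.7}$. This is acceptable by \eqref{eq:accept}. For each $c$ we then use Proposition \ref{prop:car}(ii).

Against a harmonic of frequency $\nu$, the monomial oscillates with frequency
\[
m^2-2\cD-\nu\ \in\ \Z-2\vartheta c-\nu,
\]
up to $O(p^{-1})$. So $V_c^{\rm nr}$ gains $(\tau\lambda^6)^{-1}=\epsilon_p$. The term $V_c^{\rm err}$ is acceptable by \eqref{eq:accept}.

In (III) and (IV), the terms $V_c^\flat$ contribute at most $R^{O(1)}\ell^{-1/2}\sh\delta^2$. In (V) we have $m=0$ and $-2\cD=\nu_c+O(p^{-2})$. There the harmonics of $V_c^\flat$ oscillate, and they gain $\epsilon_p$.

It remains to treat the main term $-\frac i2\lambda g_ce^{-i\nu_ct}$. It has $m=0$, and the monomial oscillates with frequency at least $1$ unless $j_1j_2=-p^2c$.

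In case (V) it produces the vector field \eqref{eq:toy} evaluated at $\beta$. This cancels $\bb'$, up to errors smaller than $\lambda^5A\rho$.

In case (III), Lemma \ref{lem:geom}(d) shows that only the control $g$ acts. The contribution to the increment of $\|E\|_*^2$ is $O(\sh gx_0\|E\|_*^2)$.

In case (IV), the numbers $j_1/p$ and $j_2/p$ are rational roots of $X^2-aX-c$, hence integers. So the legs come from a triangle with child $n$. That triangle contributes $-g_c\beta_n\bar E_{n_2}$ to the slow time derivative of $E_{n_1}$, and symmetrically, up to a phase that equals one for families. There are three possibilities.
\begin{itemize}
\item The control $\gamma_j$ is active. By Lemma \ref{lem:geom}(e), only children in generations $i\ge j-O(1)$ occur, and their amplitudes are $O(X_j)$. The rate is $O(|\gamma_j|X_j)$.
\item The control $g$ is active and $n\in\Lambda_0$. The rate is $O(gx_0)$.
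\item The child is $\pm r$. By Lemma \ref{lem:geom}(d), only the four families occur. They give $\dot E^s=-gyE^s$, and the opposite sign for the combinations $E_{n_1}-\bar E_{n_2}$.
\end{itemize}
Going backward in time, the last case increases $\|E\|_*^2$ by at most $2\sh gy|E^s|^2$. This proves (a).

\emph{Step 6: proof of (b).} For $\st>R$ we have $\rho\le e^{-R/3}A$ and $y=1+O(e^{-R/2})$. So all terms in which $\bb_\perp$ multiplies the error are negligible. Step 5 gives
\[
\|E(t-\tau)\|_*^2\le\|E\|_*^2+2\sh g|E^s|^2+\sh\ell^{-1/4}\delta^2 .
\]
To follow $E^s$, differentiate $\im\langle e,z_{\hat n}[\beta]\rangle$ for $n\in\Lambda_0$ and $\beta\in\{1,i\}$. The linearized flow preserves this pairing. So by Lemma \ref{lem:wkb}(a), the linear terms contribute only $O(H^{O(1)}\tau p^{-2}\delta)$. The pairing equals a component of $E_n$ up to $O(H^{O(1)}\delta/p)$. Both errors are $\epsilon_p\tau A\delta$.

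The quadratic terms are treated as in Steps 4 and 5, except that (I) no longer cancels. Its only relevant monomials have the axial parent $\pm\hat r$ and another parent with $5\nmid j_2$. As in (II), they have $|\cD|\ge p/2$. This proves the estimate for $E^s$. The estimate for $E^c$ follows by subtraction.
\end{proof}

\subsection{A solution trapped for all times}

\begin{proposition}\label{prop:trap}
For large $J$ there is an $H^2$ solution $v$ of \eqref{eq:wick} which is trapped at all times $t_n=n\tau\ge0$.
\end{proposition}

\begin{proof}
Let $t_{n_0}$ correspond to $\st=R$, and fix $n_1>n_0$. Consider sequences $(a_n)_{n_0\le n\le n_1}$ in $\C^4$ with $|a_n|\le\ell^{-1/8}\delta(t_n)$.

Given such a sequence, start at $t_{n_1}$ with $\xi^S=\xi^{*S}$ and $E^c=0$. At each time $t_n$, overwrite $E^s$ by $a_n$, and solve \eqref{eq:wick} back to $t_{n-1}$. Summing Proposition \ref{prop:step}(b) and (c), we obtain by induction
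\begin{equation}\label{eq:better}
\|E^c\|_*^2\lesssim J\ell^{-1/4}\delta^2,\qquad|I^S-I^{*S}|\lesssim J\lambda^{5.9}\rho,\qquad|\xi^S-\xi^{*S}|\lesssim J\lambda^{4.8}\rho/A .
\end{equation}
So every state produced is trapped.

Before overwriting at $t_{n-1}$, we have $E^s=(1+\sh g)a_n+f_n$, with $|f_n|\lesssim\sh\ell^{-1/4}\delta(t_n)$. Define a new sequence by solving forward
\[
a'_{n_0}=0,\qquad a'_{n-1}=(1+\sh g)a'_n+f_n .
\]
The homogeneous solutions decay like $e^{-\sa}$, while $\delta$ decays like $e^{-\sa/2}$. Hence $|a_n'|\lesssim J\ell^{-1/4}\delta(t_n)$.

The map $a\mapsto a'$ is continuous, so Brouwer's theorem gives a fixed point. For it, overwriting changes nothing. We obtain a true solution with $E^s(t_{n_0})=0$.

Continue this solution back to $t=0$. On $\st\le R$ we have $d\rho/d\st=-gy\rho$. So Proposition \ref{prop:step}(a) and Gronwall's inequality give
\[
\|E\|_*^2/\delta^2\lesssim e^{CJ}R\,\ell^{-1/4}\le R^{O(1)}\ell^{-1/4}\ll1 .
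\]
The last two bounds in \eqref{eq:better} persist by Proposition \ref{prop:step}(c). Thus the solution is trapped at $t_0,\dots,t_{n_1}$.

Finally let $n_1\to\infty$. The initial data are bounded in $H^2$, so a subsequence converges in $H^{3/2}$. The bounds pass to the limit by continuity of the flow and weak lower semicontinuity.
\end{proof}

\section{Conclusion of the proofs of Theorems \ref{thm:main} and \ref{thm:time}}\label{sec:end}

Put $s'=(1+s)/2$.

\begin{proposition}\label{prop:exc}
There are $c_0,C_0>0$, depending only on $s$, with the following property. For every admissible $V$ and all large $J$, there are a solution $v$ of \eqref{eq:wick}, an admissible $V'$, and a time $t_*\in[R,R^{C_0}]$ such that:
\begin{enumerate}
\item[(i)] $\|v-V\|_s\le R^{-c_0}$ for $0\le t\le R$, and $\|v-V\|_s\le R^{C_0}$ for all $t\ge0$;
\item[(ii)] $\|v-V\|_{s'}\le R^{-c_0}$ for all $t\ge0$;
\item[(iii)] $\|v(t_*)\|_s\ge R^{c_0}$;
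\item[(iv)] $\|v(t)-V'(t)\|_2$ tends to zero exponentially as $t\to+\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $V'$ from Proposition \ref{prop:car} and $v$ from Proposition \ref{prop:trap}. By Theorem \ref{thm:birk}(ii), $\Psi$ is Lipschitz from $h^\sigma$ to $H^\sigma$ on our ball, for $1\le\sigma\le2$. Also
\[
\|E\|_s\lesssim N^s\delta\le\lambda^{7/2-2s}\le\lambda^{1/2}.
\]
So Proposition \ref{prop:car}(i) and \eqref{eq:trap} give $\|v-V\|_\sigma\lesssim R^{-1}+\|\bb\|_\sigma$ for $\sigma\in\{s',s\}$.

At all times $\|\bb\|_\sigma\lesssim Ap^\sigma R$. For $\st\le1$ we have $\|\bb\|_s\lesssim Ap^s\le R^{-(s-1)/8}$. This proves (i) and (ii).

At $t_*=(J+1)/(\lambda A)$, the modes of $\Lambda_J$ and \eqref{eq:gain} give
\[
\|v(t_*)\|_s\gtrsim Ap^sR^{(s-1)/4}\gtrsim R^{(s-1)/8}.
\]
Moreover $t_*\le p^2\le R^{C_0}$. Finally, (iv) follows from \eqref{eq:trap}, \eqref{eq:sech} and the exponential decay of $\rho$.
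\end{proof}

The next lemma attaches the earlier stages to a new one. It plays the role of the history correction in \cite{Chen}.

\begin{lemma}\label{lem:hist}
Let $V$ be admissible, and let $u$ be a solution with $\|u(t)-V(t)\|_s\le Ce^{-\sigma t}$ for some $\sigma>0$. Let $v_J$ be the solutions given by Proposition \ref{prop:exc}. For large $J$ there are solutions $u_J$ such that $u_J(0)\to u(0)$ in $H^s$ and
\[
\|u_J(t)-v_J(t)\|_s\le C'e^{-\sigma't}\qquad\text{for }t\ge T_0 .
\]
Here $C'$, $\sigma'>0$ and $T_0$ do not depend on $J$.
\end{lemma}

\begin{proof}
After multiplication by $e^{i\sqrt2t}$, equation \eqref{eq:lin} is periodic in time, with some period $T$. Let $\mathsf M$ be its monodromy operator on $H^\kappa$, for $\kappa\in\{s',s\}$.

The flow of $\cL+W$ is unitary on $L^2$. Conjugating it by $(1+\cL)^{\kappa/2}$ changes it by an operator which gains one derivative. The term $V^2\bar z$ gains two derivatives after an integration by parts in time, and the last term of \eqref{eq:lin} is smoothing. So $\mathsf M$ is an invertible compact perturbation of an invertible isometry. By analytic Fredholm theory, its spectrum in the open unit disc is discrete and consists of eigenvalues of finite multiplicity.

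Choose $0<\sigma'<\sigma''<\sigma$ so that neither spectrum meets the annulus $e^{-\sigma''T}\le|z|\le e^{-\sigma'T}$. The spectral subspace inside the annulus is finite dimensional, so it is the same in both spaces. Solve the inhomogeneous equation forward from $T_0\in T\mathbb N$ on that subspace, and backward from $+\infty$ on its complement. This defines a Green operator $\mathsf G$. It is bounded on $e^{-\sigma't}L^\infty_tH^\kappa$ and on $e^{-\sigma''t}L^\infty_tH^\kappa$, uniformly in $T_0$.

Put $h_0=u-V$ and $\mathcal R(v,h)=\cN(v+h)-\cN(v)-d\cN(V)h$. Then $u_J=v_J+h_0+h_1$ solves \eqref{eq:wick} on $[T_0,\infty)$ provided that
\[
h_1=\mathsf G\big[\mathcal R(v_J,h_0+h_1)-\mathcal R(V,h_0)\big].
\]
Fix $T_0$ so large that $h_0$ is small on $[T_0,\infty)$. Since $H^{s'}$ is an algebra, Proposition \ref{prop:exc}(ii) makes this a contraction in $e^{-\sigma''t}L^\infty_tH^{s'}$. Its fixed point tends to zero as $J\to\infty$.

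By the tame product estimate, the bracket is bounded in $H^s$ by a small multiple of $\|h_1\|_s$, plus
\[
C\|v_J-V\|_s\big(\|h_0\|_{s'}+\|h_1\|_{s'}\big)+C\|h_0\|_s\big(\|v_J-V\|_{s'}+\|h_1\|_{s'}\big).
\]
By Proposition \ref{prop:exc}(i), $\sup_te^{-(\sigma''-\sigma')t}\|v_J-V\|_s\to0$. Hence the iterates, and so $h_1$, are $o(1)$ in $e^{-\sigma't}L^\infty_tH^s$.

In particular $u_J(T_0)\to u(T_0)$ in $H^s$. Solving back to time zero completes the proof.
\end{proof}

\paragraph{Proof of Theorem \ref{thm:main}.}
Set $\alpha=c_0/(2C_0)$. We construct solutions $u_k$ of \eqref{eq:wick} and times $T_k\ge k$ with three properties:
\begin{itemize}
\item $u_k$ converges exponentially in $H^s$ to an admissible solution $V_k$;
\item $\|u_k(0)-u_{k-1}(0)\|_s\le2^{-k}\mu$;
\item $\|u_k(T_i)\|_s>i\,T_i^\alpha$ for $1\le i\le k$.
\end{itemize}
Start with $u_0=V_0=0$. Given $u_k$, apply Proposition \ref{prop:exc} to $V_k$, and then Lemma \ref{lem:hist}. Let $u_{k+1}=u_J$, $V_{k+1}=V'$ and $T_{k+1}=t_*$, with $J$ large.

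The first property follows from item (iv) and the lemma. The second holds for large $J$. The inequalities at $T_1,\dots,T_k$ persist by continuity of the flow. At the new time,
\[
\|u_{k+1}(t_*)\|_s\ge R^{c_0}-C'>(k+1)R^{c_0/2}\ge(k+1)t_*^\alpha .
\]

The data $u_k(0)$ converge in $H^s$ to a limit of norm at most $\mu$. By continuity of the flow, the corresponding solution satisfies $\|u(T_i)\|_s\ge i\,T_i^\alpha$ for all $i$. Undoing the gauge transformation gives the required solution of \eqref{eq:NLS}. \qed

\paragraph{Proof of Theorem \ref{thm:time}.}
Apply Proposition \ref{prop:exc} with $V=0$ and the least $J$ such that $R^{c_0}\ge K/\mu$. Then $\|v(0)\|_s\le\mu$ and $\|v(t_*)\|_s\ge K$, with $t_*\le R^{C_0}\le(K/\mu)^{2C_0/c_0}$. \qed

\begin{thebibliography}{99}
\bibitem{Bou96} J.~Bourgain. On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE. \emph{Internat. Math. Res. Notices}, 6:277--304, 1996.
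\bibitem{Bou00} J.~Bourgain. Problems in Hamiltonian PDE's. \emph{Geom. Funct. Anal.}, Special Volume, Part I:32--56, 2000.
\bibitem{BD} J.~Bourgain and C.~Demeter. The proof of the $\ell^2$ decoupling conjecture. \emph{Ann. of Math.}, 182:351--389, 2015.
\bibitem{BGT} N.~Burq, P.~G\'erard and N.~Tzvetkov. Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds. \emph{Amer. J. Math.}, 126:569--605, 2004.
\bibitem{Chen} X.~Chen. Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus. arXiv:2611.24906, 2026.
\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao. Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation. \emph{Invent. Math.}, 181:39--113, 2010.
\bibitem{Deng} Y.~Deng. On growth of Sobolev norms for energy critical NLS on irrational tori: small energy case. \emph{Comm. Pure Appl. Math.}, 72:801--834, 2019.
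\bibitem{DG} Y.~Deng and P.~Germain. Growth of solutions to NLS on irrational tori. \emph{Int. Math. Res. Not.}, 2019(9):2919--2950.
\bibitem{Giu} F.~Giuliani. Sobolev instability in the cubic NLS equation with convolution potentials on irrational tori. arXiv:2308.13468, 2023.
\bibitem{GG} F.~Giuliani and M.~Guardia. Sobolev norms explosion for the cubic NLS on irrational tori. arXiv:2110.15845, 2021.
\bibitem{GK} B.~Gr\'ebert and T.~Kappeler. \emph{The defocusing NLS equation and its normal form}. European Mathematical Society, 2014.
\bibitem{GuK} M.~Guardia and V.~Kaloshin. Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation. \emph{J. Eur. Math. Soc.}, 17:71--149, 2015. Erratum, 19:601--602, 2017.
\bibitem{Hani} Z.~Hani. Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations. \emph{Arch. Ration. Mech. Anal.}, 211:929--964, 2014.
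\bibitem{HPTV} Z.~Hani, B.~Pausader, N.~Tzvetkov and N.~Visciglia. Modified scattering for the cubic Schr\"odinger equation on product spaces and applications. \emph{Forum Math. Pi}, 3, 2015.
\bibitem{HPSW} A.~Hrabski, Y.~Pan, G.~Staffilani and B.~Wilson. Energy transfer for solutions to the nonlinear Schr\"odinger equation on irrational tori. arXiv:2107.01459, 2021.
\bibitem{KST} T.~Kappeler, B.~Schaad and P.~Topalov. Semi-linearity of the nonlinear Fourier transform of the defocusing NLS equation. \emph{Int. Math. Res. Not.}, 2016(23):7212--7229.
\bibitem{Mol} J.-C.~Molnar. \emph{Features of the nonlinear Fourier transform for the dNLS equation}. PhD thesis, University of Zurich, 2016.
\bibitem{PTV} F.~Planchon, N.~Tzvetkov and N.~Visciglia. On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds. \emph{Anal. PDE}, 10:1123--1147, 2017.
\bibitem{Sta} G.~Staffilani. Quadratic forms for a 2-D semilinear Schr\"odinger equation. \emph{Duke Math. J.}, 86:79--107, 1997.
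\bibitem{SW} G.~Staffilani and B.~Wilson. Stability of the cubic nonlinear Schr\"odinger equation on an irrational torus. \emph{SIAM J. Math. Anal.}, 52:1318--1342, 2020.
\end{thebibliography}

\end{document}
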